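# On Single Wave Measurements of Sound-Hard Obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether a sound-hard obstacle $D\subset\mathbb R^3$ is determined by the far-field pattern generated by one plane wave $e^{ikx\cdot d}$. For every $C^2$ obstacle and every direction $d$, we prove that it is, provided that $k$ avoids a set of zero logarithmic capacity. Uniqueness holds among all $C^2$ obstacles, with no a priori information on size, shape or number of components. Although one frequency is measured, the proof lets the frequency vary in the complex plane and studies how the surfaces on which the total field satisfies the Neumann condition can move.

## 1. Introduction

Let $D\subset\mathbb R^3$ be an *obstacle*, that is, the closure of a non-empty bounded open set of class $C^2$, with connected complement $D^c$. For a frequency $k>0$ and a unit vector $d$, consider the problem
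$$
\begin{cases}\Delta u+k^2u=0&\text{in }D^c,\\ \partial_\nu u=0&\text{on }\partial D,\\ u-e^{ikx\cdot d}\ \text{ is radiating.}\end{cases}\tag{1}
$$
Its unique solution is $C^1$ up to the boundary, and its *far-field pattern* $u_\infty$ is defined by
$$u=e^{ikx\cdot d}+\frac{e^{ik|x|}}{|x|}u_\infty(x/|x|)+O(|x|^{-2}).$$
We want to know whether $u_\infty$, for a single pair $(k,d)$, determines $D$. This is the sound-hard case of Schiffer's problem [3, 11].

For sound-soft obstacles, Schiffer's classical argument produces a Dirichlet eigenfunction between two obstacles with the same data. Under a size bound it gives uniqueness from finitely many waves [4]. The necessary eigenvalue bounds fail for the Neumann condition, and much less is known. A sound-hard obstacle is determined by all directions at one frequency [9], or by an interval of frequencies with one direction [12, 14]. One wave suffices for balls [18] and within the class of polyhedra [6], and a few waves suffice for nowhere analytic boundaries [8]. A general single wave statement is claimed in the preprint [10]. We do not use it, and later works continue to treat the problem as open [5, 11].

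The closest result is due to H. Liu [11], who proposed to solve the problem almost surely, for a random incident wave. He shows that a random wave distinguishes two *prescribed* sound-soft obstacles. For sound-hard obstacles he obtains a bound on their distance, and uniqueness within a family depending on finitely many parameters. Results for prescribed pairs do not show that any measurement determines $D$. There are uncountably many competitors, and their exceptional frequencies could cover the whole half-line.

We prove almost sure uniqueness against all competitors at once. For every $D$ and $d$, the frequencies at which *some* other obstacle has the same far-field pattern form a set of zero capacity (Theorem 2.4). This set depends on $D$ and $d$, and we do not claim that it is empty.

Our starting point is the multiple frequency approach of Alberti [1]. There, non-zero constraints on solutions and their gradients are checked at $k=0$ and transported to other frequencies by analyticity, which shows that their zero sets move with $k$. A constraint of the same type governs (1). If $\partial_\nu u=0$ on a surface, then $\nabla u$, $\nabla\bar u$ and their Lie bracket are tangent to it, so no such surface passes through a point where
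$$\det\big[\ \nabla u\quad\nabla\bar u\quad[\nabla u,\nabla\bar u]\ \big]\neq0.\tag{2}$$
We follow the set where (2) and its analogues with longer brackets all fail, through complex frequencies, out to spatial infinity. There we can analyse it, thanks to a non-vanishing property which is again checked at $k=0$. The only surfaces in this set that can move turn out to be planes of symmetry, and these are handled geometrically.

Some other ingredients are classical. Lemma 3.3 adapts the Hartogs–Lelong theory of power series with holomorphic coefficients. Lemma 4.1 is a form of Hartogs' subharmonicity theorem, and our last use of it is in the spirit of Tsuji [16]. The use of the separability of $L^2$ in place of discreteness of the spectrum is due to Ramm [14].

Section 2 states the results. Section 3 studies (1) for complex $k$. Section 4 develops the multiple frequency argument, and Section 5 applies it to the inverse problem.

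We use the following conventions. A subset of $\mathbb C$ is *polar* if it lies in a Borel set of zero logarithmic capacity. Countable unions of polar sets are polar, and polar sets have Hausdorff dimension zero. The constant $-\infty$ counts as (pluri)subharmonic. The dot product on $\mathbb C^n$ is bilinear, and $f^*(z)=\overline{f(\bar z)}$, with all variables conjugated. Gradients and brackets act in the space variables. We refer to [15] for potential theory and to [2] for complex analytic sets.

## 2. Main Results

Fix $D$ and $d$. After a rotation we have $d=-e_3$. We write $x=(y,s)\in\mathbb R^2\times\mathbb R$, so that the incident wave is $e^{-iks}$. The solution $u_k$ of (1) is meromorphic in $k\in\mathbb C$. There is an entire function $q$, without zeros in $\{\operatorname{Im}k\ge0\}$, such that $q(k)u_k$ is entire (see Section 3).

### 2.1. A Multiple Frequency Approach to Neumann Surfaces

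A competitor may lie inside $D$, so we have to consider continuations of $u_k$.

**Definition 2.1.** A *family* on an open set $\Omega\subseteq\mathbb R^3$ is an entire map $k\mapsto U(\cdot,k)\in C^\infty(\Omega;\mathbb C)$ such that $\Delta U+k^2U=0$. A connected open set $\Omega$ with bounded complement is a *continuation domain* if it carries a family $U$ equal to $q(k)u_k$ outside some ball. This family is unique, by analyticity.

A *Neumann surface at* $k>0$ is a non-empty $C^2$ surface $\Gamma\subset\Omega$ on which $\partial_\nu U(\cdot,k)=0$. A *mirror at* $k$ is a plane parallel to $d$ with respect to which $u_k$ is even outside some ball.

**Theorem 2.2.** *There are a countable set $N_0\subset(0,\infty)$ and, in each continuation domain $\Omega$, a relatively closed nowhere dense set $Z$ with the following properties.*

1. *Whether $x\in Z$ depends only on the restriction of the family to a neighbourhood of $x$.*
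2. *For every $k>0$, the local flows of $\nabla\operatorname{Re}U(\cdot,k)$ and $\nabla\operatorname{Im}U(\cdot,k)$ preserve $Z$.*
3. *Suppose that $\Gamma\subset\Omega\setminus Z$ is a Neumann surface at some $k\notin N_0$. Then $\Gamma$ contains an open piece of a plane parallel to $d$. Moreover, on some interval there is a non-constant real-analytic curve of planes $\kappa\mapsto\Pi_\kappa$ such that $\Pi_\kappa$ is a mirror at $\kappa$.*

**Example 2.3.** The planes in (3) do occur. If $D$ is a solid of revolution with axis parallel to $d$, every plane through the axis gives a Neumann surface at every frequency. These planes fill $D^c$.

### 2.2. Applications to Inverse Obstacle Scattering

**Theorem 2.4.** *For every obstacle $D$ and every direction $d$ there is a polar set $E\subset(0,\infty)$ with the following property. If $k\notin E$, and if $D'$ is any obstacle whose sound-hard far-field pattern for the wave $e^{ikx\cdot d}$ equals that of $D$, then $D'=D$.*

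In particular, a frequency drawn uniformly from any interval determines $D$ with probability one. Far-field patterns are analytic, so it is enough to measure them on an open subset of the sphere.

The problem for $\lambda D$ at frequency $k$ is a rescaling of the problem for $D$ at frequency $\lambda k$. This gives a version in which the wave is prescribed.

**Corollary 2.5.** *Fix $k$, $d$ and an obstacle $D$. For all $\lambda>0$ outside a polar set, the far-field pattern of $\lambda D$ for the wave $e^{ikx\cdot d}$ determines $\lambda D$ among all sound-hard obstacles.*

## 3. The Exterior Neumann Problem

### 3.1. Well-Posedness and Behaviour at Infinity

Let $\nu$ point out of $D$ and write
$$u_k=e^{-iks}+ik\,w_k .$$
Thus $w_k$ is the radiating solution with $\partial_\nu w_k=\nu_3e^{-iks}$ on $\partial D$. Fix $R$ with $D\subset B_R=B(0,R)$, and let $\Phi_k(x)=e^{ik|x|}/(4\pi|x|)$.

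**Proposition 3.1.** *The map $k\mapsto w_k\in H^1(B_R\setminus D)$ extends meromorphically to $\mathbb C$, without poles in $\{\operatorname{Im}k\ge0\}$. Its value $w_0$ is the harmonic solution decaying at infinity, and*
$$\|w_k\|_{H^1(B_R\setminus D)}\le Ce^{C|k|}/\operatorname{Im}k,\qquad\operatorname{Im}k>0.\tag{3}$$

*Proof.* Seeking $w_k$ as a single layer potential leads to the equation $(-\frac12+K_k')\varphi=\nu_3e^{-iks}$, where $K'_k$ is compact on $L^2(\partial D)$ and entire in $k$. Since $D^c$ is connected, $-\frac12+K_0'$ is invertible [7, Chapter 3]. The analytic Fredholm theorem gives the extension and its regularity at $k=0$.

For $\operatorname{Im}k>0$ the solution belongs to $H^1(D^c)$. Multiplying Green's identity by $i\bar k$ and taking real parts gives
$$\operatorname{Im}k\,\big(\|\nabla w_k\|_2^2+|k|^2\|w_k\|_2^2\big)\le C|k|e^{R|k|}\|w_k\|_{H^1(D^c)} .$$
This excludes poles with $\operatorname{Im}k>0$ and proves (3) for $|k|\ge1$. By the limiting absorption principle [17, Lecture 4], $w_k$ converges to the radiating solution when $k$ tends to a non-zero real number from above. Hence there are no real poles, and (3) holds for $|k|\le1$ by continuity. ∎

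Take $\chi\in C_c^\infty(B_R)$ equal to $1$ near $D$. Then
$$(1-\chi)w_k=\Phi_k*F_k,\qquad F_k=2\nabla\chi\cdot\nabla w_k+w_k\Delta\chi.\tag{4}$$
Let $q$ be an entire function whose zeros are the poles of $w_k$, with multiplicity. By (4) and interior regularity, $q(k)u_k$ is a family on $D^c$.

We now expand the field in the backscattering direction $s\to+\infty$.

**Lemma 3.2.** *For bounded $y$ and large $s$ we have*
$$w_k(y,s)=e^{iks}P(y,s,k),\qquad P=\sum_{j\ge1}P_j(y,k)s^{-j}.$$
*For $y$ in any bounded subset of $\mathbb C^2$, the function $qP$ is holomorphic in $(y,1/s,k)$ for $|1/s|$ small and $k\in\mathbb C$. Moreover:*

1. *$P_1=P_1(k)$ does not depend on $y$ and is not identically zero, and $\nabla_yP_2=ikP_1(k)\,y+c(k)$ for some $c(k)\in\mathbb C^2$.*
2. *There are $R_0\ge1$ and a continuous function $A>0$ on $\{\operatorname{Im}k\ge0\}$, with $A(k)\le Ce^{C|k|}/\operatorname{Im}k$, such that*
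$$|ikP+\partial_sP|\le\frac{A(k)}{|s|},\qquad|\nabla_yP|\le\frac{A(k)}{|s|^2},\qquad|y|<3,\ |s|>R_0.\tag{5}$$

*Proof.* By (4),
$$P=\int_{B_R}\frac{e^{ik(\rho-s)}}{4\pi\rho}F_k(y',s')\,dy'ds',\qquad\rho=(s-s')\Big(1+\frac{(y-y')\cdot(y-y')}{(s-s')^2}\Big)^{1/2}.$$
The function $\rho-s$ is holomorphic in $(y,1/s)$, and
$$\rho-s=-s'+\frac{(y-y')\cdot(y-y')}{2s}+O(s^{-2}).$$
This gives the expansion and the formula for $\nabla_yP_2$. It also gives (5) with $A(k)=Ce^{C|k|}\|w_k\|_{H^1(B_R\setminus D)}$.

The coefficient $P_1$ is the far-field pattern of $w_k$ in the direction $e_3$. Green's formula yields
$$4\pi P_1=\int_{\partial D}\big(-ik\nu_3e^{-iks}w_k-\nu_3e^{-2iks}\big)\,d\sigma=ik\Big(\int_{D^c}|\nabla w_0|^2\,dx+2|D|\Big)+O(k^2)$$
as $k\to0$, which is Rayleigh's low frequency formula. Hence $P_1\not\equiv0$. ∎

### 3.2. Analyticity Properties

We show that, outside a polar set of frequencies, the continuation of one field forces the continuation of all of them.

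We use the following fact [15, Theorem 3.4.3]. Let $p_l$ be subharmonic functions that are locally uniformly bounded above, and let $p=\limsup_lp_l$. Then the upper semicontinuous regularization $\tilde p$ is subharmonic and equals $p$ outside a polar set. If $p\le c$ everywhere, then $\limsup_l\sup_Kp_l\le c$ for every compact set $K$.

**Lemma 3.3.** *Let $U$ be a family on $B(0,r_0)$ and let $r_1>r_0$. Suppose that $U(\cdot,k)$ extends to a solution in $B(0,r_1)$ for all $k$ in a non-polar set. Then $U$ extends to a family on $B(0,r_1)$.*

*Proof.* Let $\beta_l(z)=(2l+1)!!\,z^{-l}j_l(z)$, where $j_l$ is the spherical Bessel function. The functions $\beta_l$ are entire and tend to $1$ locally uniformly as $l\to\infty$. Separation of variables gives
$$U(r\omega,k)=\sum_{l\ge0}r^l\beta_l(kr)Y_l(\omega,k),\tag{6}$$
where $Y_l(\cdot,k)$ is a spherical harmonic of degree $l$ and is entire in $k$. The functions $p_l(k)=l^{-1}\log\|Y_l(\cdot,k)\|_{L^2(S^2)}$, $l\geq 1$, are subharmonic.

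For $r<r_0$, the norm in $L^2(S^2)$ of each term of (6) is at most that of the sum. Thus the $p_l$ are locally uniformly bounded above, and $p\le-\log r_0$ on $\mathbb C$. For the same reason, $p\le-\log r_1$ on a non-polar set.

A subharmonic function bounded above on $\mathbb C$ is constant. Hence $\tilde p$ is a constant, which is at most $-\log r_1$. Since $\|Y_l\|_\infty\le C(l+1)\|Y_l\|_2$, the series (6) converges locally uniformly on $B(0,r_1)\times\mathbb C$. Its sum is the required family. ∎

Let $\mathcal V$ be the countable collection of connected sets of the form $\{|x|>j\}\cup B_1\cup\dots\cup B_n$, where $j>R$ is an integer and the $B_i$ are open balls with rational centres and radii. This collection is closed under finite unions. Every connected open set with bounded complement is the union of the elements of $\mathcal V$ that it contains.

**Proposition 3.4.** *There is a polar set $N_1\subset(0,\infty)$ with the following property. Let $k\in(0,\infty)\setminus N_1$, and let $\Omega$ be a connected open set with bounded complement. If a solution of $\Delta v+k^2v=0$ in $\Omega$ equals $u_k$ outside some ball, then $\Omega$ is a continuation domain.*

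*Proof.* For $V\in\mathcal V$, let $E_V$ be the set of $k>0$ for which such a solution $v_k$ exists in $V$. Let $N_1$ be the union of those sets $E_V$ that are polar.

Suppose that $E_V$ is not polar. Let $V'$ be the set of points of $V$ near which there is a family equal to $q(k)v_k$ for all $k\in E_V$. Since $E_V$ is uncountable, these local families agree on overlaps. The set $V'$ is open and contains the exterior of a ball.

Take $x\in V\cap\overline{V'}$ and $\delta>0$ with $B(x,3\delta)\subset V$. Apply Lemma 3.3 at a point of $V'\cap B(x,\delta)$, with $r_1=2\delta$. It shows that $x\in V'$. Hence $V'=V$, and $V$ is a continuation domain.

Under the hypotheses of the proposition, every $V\in\mathcal V$ contained in $\Omega$ has $k\in E_V$. So $E_V$ is not polar, and $V$ is a continuation domain. By uniqueness, the corresponding families glue to a family on $\Omega$. ∎

## 4. A Multiple Frequency Approach to Neumann Surfaces

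### 4.1. Preliminaries

We begin with two facts from potential theory.

**Lemma 4.1.** *Let $W\subseteq\mathbb C^n$ be a domain and let $X\subset W\times\mathbb C$ be a closed analytic hypersurface. Let $h$ be pluriharmonic near $X$. Suppose that $\{(z,k)\in X:z\in K,\ h\ge c\}$ is compact for all compact $K\subset W$ and all $c\in\mathbb R$. Then*
$$\psi(z)=\sup\{h(z,k):(z,k)\in X\},\qquad\sup\emptyset=-\infty,$$
*is plurisubharmonic in $W$.*

*Proof.* By compactness, $\psi$ is upper semicontinuous and the supremum is attained on every non-empty fibre. No fibre is the whole of $\mathbb C$, because a harmonic function on $\mathbb C$ cannot tend to $-\infty$ at infinity.

Let $\psi(z_0)=h(z_0,k_0)$ with $(z_0,k_0)\in X$. Near this point, $X$ is the zero set of a Weierstrass polynomial in $k$, with roots $k_1(z),\dots,k_l(z)$. The function $l^{-1}\sum_jh(z,k_j(z))$ is pluriharmonic, is at most $\psi$, and equals $\psi$ at $z_0$. The sub-mean value inequality follows. ∎

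**Lemma 4.2.** *Let $\psi\le C$ be subharmonic in $\{\operatorname{Re}s>R_1\}$. If $\psi(s)/s\to-\infty$ as $s\to+\infty$ along the real axis, then $\psi\equiv-\infty$.*

*Proof.* For $M>0$, the function $\psi+M(\operatorname{Re}s-R_1)$ grows at most linearly. It is bounded above on the real axis, and its upper limits on the boundary line are at most $C$. The Phragmén–Lindelöf principle in the two quadrants shows that it is bounded above. Hence it is at most $C$. Let $M\to\infty$. ∎

Let $\Omega$ be a continuation domain. We extend its family to complex points. If $\overline{B(x_0,r)}\subset\Omega$, Green's representation formula on this ball extends $U$ holomorphically to
$$\{x+ix':|x-x_0|+|x'|<r\}\times\mathbb C.$$
Lemma 3.2 extends $U$ to $\mathcal B\times\mathbb C$, where
$$\mathcal B=\{(y,s)\in\mathbb C^3:|y|<1,\ \operatorname{Re}s>R_\Omega\}$$
and $R_\Omega\ge R_0$ is large. All these subsets of $\mathbb C^3$ are convex and invariant under conjugation. A non-empty intersection of two of them is therefore connected and contains real points, so the extensions agree on it. Their union $\tilde\Omega$ is connected, and $U$ and $U^*$ are holomorphic on $\tilde\Omega\times\mathbb C$.

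Put $\varepsilon=e^{2iks}$. On $\mathcal B$, away from the poles, we have $\nabla U=ikq\,e^{-iks}L$ and $\nabla U^*=-ikq^*e^{-iks}L'$, where
$$L=\big(\varepsilon\nabla_yP,\ -1+\varepsilon(ikP+\partial_sP)\big),\qquad L'=\big(\nabla_yP^*,\ -\varepsilon-ikP^*+\partial_sP^*\big).\tag{7}$$

The *rank* at a point of $\tilde\Omega\times\mathbb C$ is the dimension of the space spanned there by $\nabla U$, $\nabla U^*$ and all their iterated Lie brackets. Let $m$ be its maximum, and set
$$S=\{\text{rank}<m\}.$$
This is a proper analytic subset of $\tilde\Omega\times\mathbb C$, invariant under conjugation. The value $m$ is attained on a dense set, so it does not depend on $\Omega$. For $\operatorname{Im}k>0$ and $s\to+\infty$ we have
$$L\times L'=-s^{-2}\,e_3\times(\nabla_yP_2^*,0)+O(s^{-3}).$$
By Lemma 3.2(1), $\nabla U\times\nabla U^*\not\equiv0$. Thus $m\in\{2,3\}$.

The rank is constant along the flow $\phi_t$ of $\nabla U$ or of $\nabla U^*$ (see [13]). Indeed, for any bracket $Q$, the pull-back $\phi_t^*Q$ at a given point is analytic in $t$, and its derivatives at $t=0$ are values of longer brackets. Consequently both fields are tangent to every irreducible component of $S$, and their flows preserve each component.

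We call a three-dimensional irreducible component of $S$ *stationary* if it has the form $Y\times\mathbb C$, *monochromatic* if $k$ is constant on it, and *moving* otherwise.

### 4.2. Moving Components

Let $\mathcal F$ be the collection of vector fields
$$e_3,\qquad(\nabla_yP_j,0),\qquad(\nabla_yP_j^*,0),\qquad j\ge1.$$
They are defined on all of $\mathbb C^3$ when $q(k)q^*(k)\ne0$. Consider the open set
$$\mathcal D=\{(y,s,k)\in\mathcal B\times\mathbb C:\ \operatorname{Im}k>0,\ \ 2A(k)|e^{2iks}|<\operatorname{Re}s\},$$
in which the incident wave dominates. The proof of the next lemma is postponed to the end of this subsection.

**Lemma 4.3.** *Let $(y_0,s_0,k)\in\mathcal D$, with $q^*(k)\neq0$ and $P_1^*(k)\ne0$. Let $\Sigma\subset\mathbb C^3$ be a germ of a smooth complex surface at $(y_0,s_0)$, tangent to $L$ and $L'$. Then $\Sigma$ is tangent to all the fields in $\mathcal F$.*

**Proposition 4.4.** *The fields in $\mathcal F$ are tangent to every moving component $X$, at all regular points where they are defined.*

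*Proof.* Suppose first that $X$ meets $\mathcal D$. On a dense open subset of $X\cap\mathcal D$, the set $X$ is smooth, $dk\neq0$ on its tangent space, $q^*(k)\ne0$ and $P^*_1(k)\ne0$. Lemma 4.3 applies there to the slices $k=\text{const}$. Since $X$ is irreducible, the identity theorem gives the claim on all of $X$. If the conjugate component $\bar X$ meets $\mathcal D$, the claim follows by conjugation.

Suppose now that neither $X$ nor $\bar X$ meets $\mathcal D$. We show that $X$ is stationary, which is a contradiction. Every point of $X\cup\bar X$ over $\mathcal B$ with $\operatorname{Im}k>0$ satisfies
$$\operatorname{Re}s\le2A(k)e^{-2\operatorname{Im}(ks)}.\tag{8}$$
The function $k$ is open on $X$ and on $\bar X$, and $A$ is continuous. Therefore (8) also holds when $\operatorname{Im}k=0$.

Consider the pluriharmonic function
$$h=-\operatorname{Re}(k^2s)=-|k|^2\operatorname{Re}s+2\operatorname{Im}k\,\operatorname{Im}(ks).$$
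For $\operatorname{Im}k\geq 0$, inequality (8) and the bound on $A$ give
$$2\operatorname{Im}k\,\operatorname{Im}(ks)\le\operatorname{Im}k\,\log(2A(k))\le C_1(1+|k|^2).$$
Since $h$ is invariant under conjugation, it follows that
$$h\le C_1-(\operatorname{Re}s-C_1)|k|^2\qquad\text{on }X\cap(\mathcal B\times\mathbb C).\tag{9}$$
For real $s$, (8) gives $s\le2A(k)$ if $\operatorname{Im}k\ge0$, and $s\le2A(\bar k)$ otherwise. As $A$ is locally bounded,
$$\inf\{|k|:(y,s,k)\in X,\ |y|<1\}\longrightarrow\infty\qquad\text{as }s\to+\infty.\tag{10}$$

Fix $y$ with $|y|<1$, and let $R_1=\max(R_\Omega,C_1+1)$. The slice $\{(s,k):\operatorname{Re}s>R_1,\ (y,s,k)\in X\}$ is locally the zero set of one holomorphic function. By (10) it is a proper subset, so it is empty or a hypersurface. By (9), Lemma 4.1 applies to it and gives a subharmonic function $\psi(s)\le C_1$. By (9) and (10), $\psi(s)/s\to-\infty$ along the real axis. Lemma 4.2 gives $\psi\equiv-\infty$, so the slice is empty.

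Thus $X$ has no points over the open set $O=\{|y|<1,\ \operatorname{Re}s>R_1\}$. In particular, $Y_0=\{z\in\tilde\Omega:(z,0)\in X\}$ is a proper analytic subset of $\tilde\Omega$. Apply Lemma 4.1 on the domain $\tilde\Omega\setminus Y_0$, now with $h=-\log|k|$. The resulting plurisubharmonic function equals $-\infty$ on $O$, hence everywhere. Therefore $X\subseteq Y_0\times\mathbb C$. Being irreducible of dimension three, $X$ is stationary. ∎

*Proof of Lemma 4.3.* The frequency $k$ is fixed throughout. By (7), the trajectories of $L$ solve
$$\frac{dy}{ds}=\frac{\varepsilon\nabla_yP}{-1+\varepsilon(ikP+\partial_sP)}.\tag{11}$$
Along the half-line $s=s_0+t$, $t\ge0$, the factor $\varepsilon$ decays exponentially. By (5), the denominator in (11) has modulus at least $1/2$, and $y$ moves by at most
$$2A(k)|e^{2iks_0}|\int_0^\infty\frac{dt}{(\operatorname{Re}s_0+t)^2}<1 .$$
So the trajectory exists for all $t\ge0$ and stays in $\{|y|<2\}$. The same holds for nearby initial points.

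Parametrize the smooth curve $\Sigma\cap\{s=s_0\}$ by $\tau$ in a small disc, and let $y(\tau,s)$ be the corresponding solutions of (11). They continue $\Sigma$ to a connected immersed surface over a half-strip in $s$. By the identity theorem, this surface is tangent to $L'$ as well as to $L$. For the same reason, it is enough to prove the lemma for large $t$. All the estimates below refer to $t\to\infty$.

We have $y(\tau,s)=y_\infty(\tau)+O(\varepsilon)$ for a holomorphic function $y_\infty$. The variational equation of (11) has integrable coefficients, so $y_\infty'(0)\ne0$. Choose holomorphic coordinates $(\xi,\eta)$ near $y_\infty(0)$ in which $y_\infty(\tau)=(0,\tau)$. For large $t$, and $\eta$ in a fixed disc, the surface is a graph $\xi=g(\eta,s)$ with $g,\partial_\eta g=O(\varepsilon)$. We shrink the disc whenever Cauchy's estimate is used.

Set $a=\nabla\xi\cdot\nabla_yP$ and $b=\nabla\eta\cdot\nabla_yP$. Define $a'$ and $b'$ in the same way, with $P^*$ in place of $P$. These four functions are holomorphic in $(\xi,\eta,1/s)$ and are $O(s^{-2})$. Tangency to $L$ and $L'$ means that, at $\xi=g$,
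$$\big(-1+\varepsilon(ikP+\partial_sP)\big)\,\partial_sg=\varepsilon(a-b\,\partial_\eta g),\tag{12}$$
$$\big(-\varepsilon-ikP^*+\partial_sP^*\big)\,\partial_sg=a'-b'\,\partial_\eta g.\tag{13}$$
From (12) we obtain
$$\partial_sg=-\varepsilon\,a(0,\eta,s)+O(\varepsilon^2).\tag{14}$$
Then (13) gives $a'(0,\eta,s)=O(\varepsilon)$. A holomorphic function of $1/s$ that decays exponentially is zero, so $a'(0,\eta,s)\equiv0$.

The right-hand side of (13) is now $O(s^{-2})(|g|+|\partial_\eta g|)$. The coefficient on the left is $-ikP_1^*(k)/s+O(s^{-2})$, with $P_1^*(k)\neq0$. Hence
$$|\partial_sg|\le C\big(|g|+|\partial_\eta g|\big)/|s|.\tag{15}$$

Suppose that $a(0,\eta,s)=a_l(\eta)s^{-l}+O(s^{-l-1})$ with $a_l\not\equiv0$. Integrating (14) from infinity gives $g=O(\varepsilon s^{-l})$, and Cauchy's estimate gives the same bound for $\partial_\eta g$. By (15), $\partial_sg=O(\varepsilon s^{-l-1})$, which contradicts (14). Thus $a(0,\eta,s)\equiv0$.

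Along each trajectory we therefore have $|d\xi/dt|\le C|\varepsilon||\xi|$ and $\xi\to0$. Gronwall's inequality gives $\xi\equiv0$. So the surface is the cylinder $\{\xi=0\}$, which is tangent to $e_3$. Expanding the identities $a=a'=0$ in powers of $1/s$ shows that it is tangent to the other fields of $\mathcal F$. ∎

### 4.3. Neumann Surfaces

We now return to real points and real frequencies.

**Lemma 4.5.** *Let $k>0$ with $P_1(k)\ne0$. A connected real-analytic surface in $\mathbb R^3$ that is tangent to all the fields in $\mathcal F$ lies in a mirror at $k$.*

*Proof.* Since $\nu_3=0$, the surface is locally a cylinder over a curve $\gamma\subset\mathbb R^2$. By Lemma 3.2(1), we have $\nu\cdot(y-y_1)=0$ on $\gamma$ for some $y_1\in\mathbb C^2$. Taking real parts shows that $\gamma$ lies on a line through $\operatorname{Re}y_1$. So the surface lies in a plane $\Pi$ parallel to $d$.

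Since $\nu\cdot\nabla_yP_j=0$ on $\gamma$ for all $j$, we have $\partial_\nu u_k=0$ for $y\in\gamma$ and large $s$. By analyticity, this holds on all of $\Pi$ outside a large ball centred on $\Pi$. The odd part of $u_k$ then has zero Cauchy data on $\Pi$, and so it vanishes outside that ball. ∎

*Proof of Theorem 2.2.* Let $Z$ be the set of real points of the surfaces $Y$ such that $Y\times\mathbb C$ is a stationary component of $S$. Equivalently, $x\in Z$ if the analytic set $\{z:\{z\}\times\mathbb C\subset S\}$ has dimension two at $x$. This proves (1), and shows that $Z$ is closed and nowhere dense in $\Omega$. For $k>0$, the fields in (2) are linear combinations of $\nabla U$ and $\nabla U^*$, which are tangent to each $Y$. This proves (2).

We next define $N_0$. Consider a continuation domain $V\in\mathcal V$ and its set $S$. Let $S_0\subset S$ consist of the singular points of $S$, the components of dimension at most two, and the regular points of moving components at which $dk$ vanishes on the tangent space. Write $S_0$ as a countable union of connected complex manifolds of dimension at most two. Let $N_0$ consist of the positive numbers among:

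- the zeros of $P_1$;
- the values of $k$ on monochromatic components, for all such $V$;
- the values of $k$ on those of the above manifolds on which $k$ is constant, for all such $V$.

This set is countable. For $k\notin N_0$, the slice of $S_0$ at $k$ is a countable union of points and complex curves. Its real points therefore form a set of zero area.

Let $\Gamma$ and $k$ be as in (3). After shrinking $\Gamma$, we may assume that $\Omega\in\mathcal V$. The fields $\nabla\operatorname{Re}U$ and $\nabla\operatorname{Im}U$ are tangent to $\Gamma$, and hence so are their brackets. Thus the rank is at most two on $\Gamma\times\{k\}$. If the two fields are linearly dependent throughout $\Gamma$, the rank is at most one on an open piece of it. Shrinking $\Gamma$ again, we are left with two cases.

*Case 1: $\Gamma\times\{k\}\subset S$.* Choose $x_0\in\Gamma$ with $(x_0,k)\notin S_0$. This is a regular point of $S$ on a three-dimensional component $X$. Since $x_0\notin Z$ and $k\notin N_0$, this component is moving, and $dk\ne0$ on its tangent space at $(x_0,k)$.

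Near this point, $X=S$ is smooth and invariant under conjugation. Its real points therefore form a real-analytic hypersurface of $\mathbb R^4$. For $\kappa$ near $k$, the slices $\Gamma_\kappa$ of this hypersurface are real-analytic surfaces depending analytically on $\kappa$, and $\Gamma_k=\Gamma$ near $x_0$. By Proposition 4.4 and Lemma 4.5, each $\Gamma_\kappa$ lies in a mirror $\Pi_\kappa$. If $\Pi_\kappa$ were constant, $\partial/\partial k$ would be tangent to $X$ near $(x_0,k)$, hence everywhere, and $X$ would be stationary. This proves (3) in Case 1.

*Case 2: $m=2$ and $\nabla U\times\nabla U^*\ne0$ on $\Gamma\times\{k\}$.* Since $m=2$, the two gradients span an involutive distribution wherever they are independent. At generic points of $\mathcal D$, the Frobenius theorem provides a surface to which Lemma 4.3 applies. Hence
$$Q\cdot(\nabla U\times\nabla U^*)=0,\qquad Q\in\mathcal F,$$
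on an open set, and so on $\tilde\Omega\times\mathbb C$ away from the poles.

Fix $x_0\in\Gamma$. For $\kappa$ near $k$, the real leaves of the distribution near $x_0$ lie in mirrors at $\kappa$, by Lemma 4.5. Near $x_0$, the surface $\Gamma$ is one of these leaves. Let $\Pi_\kappa$ be the plane of the leaf through $x_0+(\kappa-k)\nu(x_0)$ at frequency $\kappa$. It depends analytically on $\kappa$. It is not constant, because this point leaves $\Pi_k$. ∎

## 5. Applications to Inverse Obstacle Scattering

### 5.1. Removal of the Mirrors

Set $N=N_0\cup N_1$, which is polar. We call $(D',k)$ an *admissible pair* if $k\in(0,\infty)\setminus N$ and $D'$ is an obstacle with the same far-field pattern as $D$ at $k$. The case $D'=D$ is allowed.

By Rellich's lemma [3], the total field $u'$ of an admissible pair equals $u_k$ outside a ball. By Proposition 3.4, $(D')^c$ is a continuation domain, and its family satisfies $U(\cdot,k)=q(k)u'$.

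**Lemma 5.1.** *Let $T_\theta$ be a smooth curve of rigid motions acting only on $y$, with $T_0=\mathrm{id}$, and let $K=\partial_\theta T_\theta|_{\theta=0}$. Let $D'$ be an obstacle. Suppose that, for all $\theta$ in a set $\Theta$ that is dense near $0$, the obstacle $T_\theta D'$ belongs to an admissible pair $(T_\theta D',k_\theta)$. Then $K$ is tangent to $\partial D'$.*

*Proof.* For small $\theta$, the surface $\partial(T_\theta D')$ is a normal graph over $\partial D'$. So any two of the exteriors $(T_\theta D')^c$ have connected intersection. For small $\theta\in\Theta$, their families therefore glue to a family on their union $\Omega$, which is a continuation domain. The part of $\partial(T_\theta D')$ lying in $\Omega$, if non-empty, is a Neumann surface at $k_\theta$.

Let $\Lambda=\{p\in\partial D':K(p)\cdot\nu(p)\ne0\}$, and suppose that $p\in\Lambda$. Then $p\notin T_\theta D'$ for small $\theta$ of a suitable sign, so $p\in\Omega$. Moreover, $(p',\theta)\mapsto T_\theta p'$ is a local diffeomorphism from $\partial D'\times\mathbb R$ to $\mathbb R^3$ near $(p,0)$. Since $Z$ is closed and nowhere dense, there are pairs $(p',\theta)$ arbitrarily close to $(p,0)$ with $\theta\in\Theta$ and $T_\theta p'\notin Z$.

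Apply Theorem 2.2(3) to arbitrarily small pieces of $\partial(T_\theta D')$ around $T_\theta p'$. Since $T_\theta$ preserves the direction $e_3$, we obtain $\nu_3(p')=0$. By continuity, $\nu_3(p)=0$.

Thus $e_3$ is tangent to the open set $\Lambda$, which is therefore locally a cylinder. Along its generators both $\nu$ and $K$ are constant, so $K\cdot\nu$ keeps the same non-zero value. Hence the whole line $p+\mathbb Re_3$ lies in $\Lambda$. This contradicts the boundedness of $D'$, so $\Lambda$ is empty. ∎

**Proposition 5.2.** *Let $(D',k)$ be an admissible pair and let $\Omega$ be any continuation domain. No open piece of $\partial D'$ is a Neumann surface at $k$ contained in $\Omega\setminus Z$.*

*Proof.* Suppose that there is such a piece. By Theorem 2.2(3), $\partial D'$ contains an open piece of a plane parallel to $d$, and there is a non-constant analytic curve of mirrors $\Pi_\kappa$.

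Let $\sigma_\kappa$ be the reflection in $\Pi_\kappa$. The total field of $\sigma_\kappa D$ at frequency $\kappa$ is $u_\kappa\circ\sigma_\kappa$, which equals $u_\kappa$ outside a ball. Thus $(\sigma_\kappa D,\kappa)$ is admissible for the dense set of $\kappa\notin N$.

Choose $\kappa_0$ at which $\partial_\kappa\sigma_\kappa\ne0$. Apply Lemma 5.1 to $\sigma_{\kappa_0}D$, with $T_\theta=\sigma_{\kappa_0+\theta}\sigma_{\kappa_0}$. The field $K$ is non-zero, and its flow preserves the compact set $\sigma_{\kappa_0}D$. It therefore generates rotations rather than translations. Hence $D$ is a solid of revolution about an axis parallel to $d$.

Now let $T_\theta$ be the rotations about this axis. They leave $u_k$ invariant, so $(T_\theta D',k)$ is admissible for all $\theta$. By Lemma 5.1, their generator is tangent to $\partial D'$. However, on a plane parallel to the axis, the normal component of this generator is a non-constant affine function. So $\partial D'$ contains no open piece of such a plane, which is a contradiction. ∎

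### 5.2. Proof of Uniqueness

A *cell* of an admissible pair $(D',k)$ is a connected component $G$ of $(D')^c\setminus Z$, together with the restriction of the family to $G$. There may be uncountably many admissible pairs, but they share few cells.

**Lemma 5.3.** *Two cells whose families agree on a non-empty open set are equal. Consequently, the cells of all admissible pairs form a countable collection.*

*Proof.* For $j=1,2$, let $G_j$ be a cell of $(D_j,k_j)$, and let $U_j$ be the family on $D_j^c$. Let $H$ be a component of $G_1\cap G_2$ on which $U_1=U_2$. If $H\ne G_1$, there is a point $p\in G_1\cap\partial H$. It lies in $D_2^c$ or on $\partial D_2$.

Suppose that $p\in D_2^c$. Take a ball $B\subset G_1\cap D_2^c$ around $p$. It meets $H$, so $U_1=U_2$ on $B$. By Theorem 2.2(1), $B$ does not meet the set $Z$ of $D_2^c$. Hence $B\subset G_2$ and $B\subset H$, which is impossible.

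Suppose that $p\in\partial D_2$. Take a neighbourhood $B\subset G_1$ of $p$ such that $B\cap D_2^c$ is connected. This set meets $H$, so $U_1=U_2$ on it. Then $B\cap\partial D_2$ is a Neumann surface at $k_2$ for $U_1$, and it lies in $G_1$. This contradicts Proposition 5.2.

Thus $H=G_1$, and in the same way $H=G_2$.

Finally, each cell contains a rational ball on which its family is that of some continuation domain $V\in\mathcal V$. By the first part, the ball and $V$ determine the cell. ∎

**Lemma 5.4.** *Let $G$ be a bounded cell. There are only countably many $k$ such that $G$ is a cell of some admissible pair $(D',k)$.*

*Proof.* Let $(D',k)$ be such a pair, with total field $u'$. By Theorem 2.2(2), the indicator function $\mathbf 1_G$ is constant along the trajectories of $\nabla\operatorname{Re}U(\cdot,k)$ and $\nabla\operatorname{Im}U(\cdot,k)$ in $(D')^c$. Hence $\nabla u'\cdot\nabla\mathbf 1_G=0$, and
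$$\operatorname{div}(\mathbf 1_G\nabla u')=-k^2\mathbf 1_Gu'$$
in the sense of distributions in $(D')^c$.

Let $\delta=\operatorname{dist}(\cdot,D')$. Let $\vartheta$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Test the equation with $\varphi\,\vartheta(\delta/t)$, where $\varphi\in C_c^1(\mathbb R^3)$ and $t>0$ is small. The term containing $\vartheta'$ is bounded by
$$\frac Ct\int_{\{0<\delta<2t\}}|\nabla u'\cdot\nabla\delta|\,dx .$$
This tends to zero with $t$, because $u'$ is $C^1$ up to $\partial D'$ and $\partial_\nu u'=0$. Therefore
$$\int_G\nabla u'\cdot\nabla\varphi\,dx=k^2\int_Gu'\varphi\,dx.\tag{16}$$
No regularity of $\partial G$ has been used.

Let $u'$ and $u''$ come from two such pairs, with frequencies $k'\ne k''$. Their restrictions to $G$ extend to functions in $C^1_c(\mathbb R^3)$. So the conjugate of each may be used as $\varphi$ in (16) for the other. This gives
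$$(k'^2-k''^2)\int_Gu'\,\overline{u''}\,dx=0 .$$
By analyticity, neither function vanishes identically on $G$. Distinct frequencies thus give non-zero orthogonal elements of the separable space $L^2(G)$, and the claim follows. ∎

*Proof of Theorem 2.4.* Let $E$ be the union of $N$ and of the sets of frequencies in Lemma 5.4, over all bounded cells. By Lemma 5.3, $E$ is polar.

Let $k\notin E$, and suppose that $D'$ has the same far-field pattern as $D$ at $k$. Both $(D,k)$ and $(D',k)$ are admissible, and by the choice of $E$ all their cells are unbounded. Outside a large ball the two families agree, and so do the two sets $Z$. By Lemma 5.3, every cell of either pair is therefore a cell of the other.

The union of these cells is dense both in $D^c$ and in $(D')^c$. Hence $D$ and $D'$ have the same interior, and $D=D'$. ∎
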